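\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{claim}{Claim}[section]
\newtheorem{fact}[claim]{Fact}
\newtheorem{defn}[claim]{Definition}
\newtheorem{cor}[claim]{Corollary}
\theoremstyle{remark}
\newtheorem{subclaim}{Subclaim}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\pr}{Pr}
\DeclareMathOperator{\pp}{pp}
\newcommand{\subs}{\subseteq}
\numberwithin{equation}{section}

\begin{document}
\title[Colorings in uncountable cofinality]{The successor of a singular cardinal of uncountable cofinality is not J\'onsson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that $\pr_1(\mu^+,\mu^+,\mu^+,\cf(\mu))$ holds for every singular cardinal $\mu$ of uncountable cofinality. In particular, $\mu^+$ carries a J\'onsson algebra. This answers a question of Shelah in all uncountable cofinalities.
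\end{abstract}
\maketitle

\section{Introduction}

This paper shows that the successor of a singular cardinal of uncountable cofinality always carries a strong coloring of pairs with the largest possible number of colors. Eisworth and Shelah \cite{ES1} proved this when the singular cardinal is not a limit of regular J\'onsson cardinals. Theorem~\ref{main} below says that there are no exceptions.

Unless we say otherwise, $\mu$ is singular, $\kappa=\cf(\mu)$ is uncountable, and $\lambda=\mu^+$. The colorings we are after are described by the following principle from \cite{Shg}.

\begin{defn}
A \emph{block} is a nonempty subset of $\lambda$ of cardinality less than $\kappa$. For $\theta\leq\lambda$, the principle $\pr_1(\lambda,\lambda,\theta,\kappa)$ asserts that there is $c:[\lambda]^2\to\theta$ with the following property. For every family $\mathcal A$ of $\lambda$ pairwise disjoint blocks and every $\tau<\theta$, there are distinct $a,b\in\mathcal A$ such that $c(\alpha,\beta)=\tau$ for all $\alpha\in a$ and $\beta\in b$.
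\end{defn}

Blocks with one element give $\lambda\nrightarrow[\lambda]^2_\theta$: some coloring of pairs takes all $\theta$ values on every subset of $\lambda$ of size $\lambda$. When $\theta=\lambda$, such a coloring makes $\lambda$ into an algebra with no proper subalgebra of size $\lambda$. An algebra of this kind, with countably many operations, is a \emph{J\'onsson algebra}, and a cardinal is \emph{J\'onsson} if it carries none.

Shelah \cite[Question 8.4]{Sh666} asks whether the successor of a singular $\mu$ must carry a J\'onsson algebra, and whether it must even satisfy $\pr_1(\mu^+,\mu^+,\mu^+,\cf(\mu))$. He proved in ZFC that one can have $\cf(\mu)$ colors \cite[Chapter II, 4.1]{Shg}. The known ways of getting $\mu^+$ colors all need an additional hypothesis. Erd\H{o}s, Hajnal and Rado \cite{EHR} assumed $2^\mu=\mu^+$, and Todor\v{c}evi\'c \cite{T} lifted colorings along a scale. The results of \cite{Sh413} and \cite{ES1} use winning strategies in J\'onsson games below $\mu$. Eisworth \cite{E2} derived $\pr_1(\mu^+,\mu^+,\mu^+,\cf(\mu))$ from $\pp(\mu)=\mu^+$, and Rinot \cite{R1} showed that this principle is equivalent to $\mu^+\nrightarrow[\mu^+]^2_{\mu^+}$. It is also known that the least counterexample would have countable cofinality, but this does not rule out later counterexamples of uncountable cofinality. The survey \cite{R2} describes this work, and lists even $\mu^+\nrightarrow[\mu^+]^2_{\cf(\mu)^+}$ as an open problem.

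By Eisworth's theorem we only have to deal with the case $\pp(\mu)>\mu^+$. We do not assume that any cardinal below $\mu$ has a strong coloring. Instead, the large value of $\pp(\mu)$ is used to construct certain exact upper bounds, and the colors are read off from these.

Let $J$ be a proper ideal on a set $X$. For ordinal-valued functions on $X$, we write $u<_Jv$ if $\{x:u(x)\geq v(x)\}\in J$, and similarly for $\leq_J$. For the ideal of bounded subsets of $\kappa$ we write $<^*$ and $\leq^*$. An \emph{exact upper bound} of a $<_J$-increasing sequence $\langle p_\beta:\beta<\lambda\rangle$ is a function $h$ such that $p_\beta<_Jh$ for all $\beta$, and every $u<_Jh$ satisfies $u<_Jp_\beta$ for some $\beta$. Such an $h$ is a $\leq_J$-least upper bound, so it is unique modulo $J$. We need the following theorem of Shelah.

\begin{fact}[{\cite[Lemma 2.19 and Theorem 2.15]{AM}}]\label{eub}
Let $J$ be a proper ideal on a set $X$ of cardinality $\kappa$, and let $\langle p_\beta:\beta<\lambda\rangle$ be $<_J$-increasing. Suppose that for each limit $\beta<\lambda$ there are a club $e\subs\beta$ and an ordinal $\beta'\in[\beta,\lambda)$ such that the pointwise supremum of $\{p_\alpha:\alpha\in e\}$ is $<_Jp_{\beta'}$. Then the sequence has an exact upper bound $h$, and
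\[
\{x\in X:\cf(h(x))\leq\sigma\}\in J\quad\text{for every }\sigma<\mu.
\]
\end{fact}

The cited results treat one regular $\sigma\in(\kappa,\mu)$ at a time. By uniqueness, the same $h$ serves for all of them.

We also need a way to store a few ordinals below $\kappa$ in a pair $\alpha<\beta$. The next claim is a local form of Shelah's coloring with $\cf(\mu)$ colors; compare the $\Gamma$ lemma of \cite{E2}. We include its proof because the order of the quantifiers will matter.

\begin{claim}\label{code}
There is $d:[\lambda]^2\to{}^4\kappa$ such that for every family $\mathcal A$ of $\lambda$ pairwise disjoint blocks there is a club $E\subs\lambda$ with the following property. Whenever $\epsilon<\gamma\in E$, $b$ is a block with $\min(b)\geq\gamma$, and $t\in{}^4\kappa$, there is $a\in\mathcal A$ such that $a\subs(\epsilon,\gamma)$ and $d$ is constantly $t$ on $a\times b$.
\end{claim}

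\begin{proof}
By \cite[Chapter II, 1.5]{Shg} there are an increasing sequence $\langle\lambda_n:n<\kappa\rangle$ of regular cardinals above $\kappa$, cofinal in $\mu$, and a sequence $\langle f_\alpha:\alpha<\lambda\rangle$ that is $<^*$-increasing and cofinal in $\prod_{n<\kappa}\lambda_n$. For $\alpha<\beta$ let
\[
\Gamma(\alpha,\beta)=\sup\{n<\kappa:f_\alpha(n)\geq f_\beta(n)\}.
\]
Fix $q:\kappa\to{}^4\kappa$ taking every value unboundedly often, and let $d=q\circ\Gamma$.

Let $\mathcal A$ be given. For $a\in\mathcal A$ put $f_a(n)=\min\{f_\alpha(n):\alpha\in a\}$. Since $|a|<\kappa$, this function eventually agrees with $f_{\min(a)}$.

Fix $\epsilon<\lambda$. The functions $f_a$ with $a\in\mathcal A$ and $\min(a)>\epsilon$ are cofinal in the product. So there is $n_\epsilon<\kappa$ such that, whenever $n_\epsilon\leq n<\kappa$ and $\zeta<\lambda_n$, we can choose $a(n,\zeta)\in\mathcal A$ with $\min(a(n,\zeta))>\epsilon$ and $f_{a(n,\zeta)}(n)>\zeta$. Define
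\[
w(l)=\sup\{f_\alpha(l):n_\epsilon\leq n<l,\ \zeta<\lambda_n,\ \alpha\in a(n,\zeta)\}.
\]
Fewer than $\lambda_l$ ordinals are involved, so $w(l)<\lambda_l$. Choose $\epsilon^*<\lambda$ above all the sets $a(n,\zeta)$ such that $w<^*f_{\epsilon^*}$. Let $E$ be the club of nonzero ordinals closed under $\epsilon\mapsto\epsilon^*$.

Now take $\epsilon$, $\gamma$, $b$ and $t$ as in the statement, with $w$ and $a(n,\zeta)$ the objects chosen for this $\epsilon$. We have $w<^*f_\beta$ for each $\beta\in b$. Since $|b|<\kappa$, there is $n\geq n_\epsilon$ such that $q(n)=t$ and $w(l)<f_\beta(l)$ for all $l>n$ and $\beta\in b$. Let $\zeta=\sup\{f_\beta(n):\beta\in b\}$ and $a=a(n,\zeta)$. Then $a\subs(\epsilon,\gamma)$. For $\alpha\in a$ and $\beta\in b$ we have $f_\alpha(n)>f_\beta(n)$, while $f_\alpha(l)\leq w(l)<f_\beta(l)$ for $l>n$. Hence $\Gamma(\alpha,\beta)=n$.
\end{proof}

\section{Club guessing and exact upper bounds}

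In this section we attach to each $\beta<\lambda$ a small collection of functions from $\lambda$ to $\mu$. Their values just below a guessed point will be prescribed in advance, independently of $\beta$. The next section assembles these functions into a coloring of pairs. We work under the following assumption.

\begin{itemize}
\item[$(\ast)$] $\langle\rho_k:k<\kappa\rangle$ is an increasing sequence of regular cardinals above $\kappa$, cofinal in $\mu$, and any $\lambda$ members of $\prod_{k<\kappa}\rho_k$ have a $<^*$-upper bound in this product.
\end{itemize}

Let $\mu_k=\max\{\kappa,\sup_{l<k}\rho_l\}$. The $\mu_k$ are non-decreasing and cofinal in $\mu$, and $\kappa\leq\mu_k<\rho_k$.

We start with a covering matrix, to use the terminology of \cite{V}; the construction is standard. For $0<\beta<\lambda$ fix a surjection $s_\beta:\mu\to\beta$, and for limit $\beta$ fix a club $e_\beta\subs\beta$ of order type $\cf(\beta)$. Let $x(\beta,k)$ be $s_\beta[\mu_k]\cup e_\beta$ if $\beta$ is a limit with $\cf(\beta)\leq\mu_k$, and $s_\beta[\mu_k]$ otherwise. Put $y(0,k)=\emptyset$, and for $\beta>0$ put
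\[
y(\beta,k)=x(\beta,k)\cup\bigcup\{y(\alpha,k):\alpha\in x(\beta,k)\}.
\]
Induction on $\beta$ gives the following.
\begin{itemize}
\item[(Y1)] The sets $y(\beta,k)$ increase with $k$, their union is $\beta$, and $|y(\beta,k)|\leq\mu_k$.
\item[(Y2)] If $\alpha\in y(\beta,k)$, then $y(\alpha,k)\subs y(\beta,k)\cap\alpha$.
\item[(Y3)] If $\beta$ is a limit, then $e_\beta\subs y(\beta,k)$ for all large enough $k$.
\end{itemize}

Next we recall Shelah's club-guessing theorem for uncountable cofinality.

\begin{fact}[{\cite[Theorem 2]{ES2}}]\label{guess}
There are a stationary set $S\subs\lambda$ and clubs $C_\delta\subs\delta$ of order type $\kappa$, for $\delta\in S$, such that
\begin{itemize}
\item the cofinalities of the non-accumulation points of $C_\delta$ form a strictly increasing sequence cofinal in $\mu$, and
\item every club of $\lambda$ includes $C_\delta$ for stationarily many $\delta\in S$.
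\end{itemize}
\end{fact}

For $\delta\in S$, choose an increasing sequence $\langle\gamma^\delta_i:i<\kappa\rangle$ of members of $C_\delta$ with
\begin{equation}\label{cof}
\cf(\gamma^\delta_i)>\mu_i.
\end{equation}
This sequence is cofinal in $\delta$. We say that $\delta$ \emph{guesses} $E$ if $\delta\in S$ and $C_\delta\subs E$.

\begin{claim}\label{library}
Assume $(\ast)$. There are functions
\[
G_{\beta,m,i,k}:\lambda\to\mu\qquad(\beta<\lambda,\ m,i,k<\kappa)
\]
such that for every club $E\subs\lambda$ and every $\xi<\mu$ there are an ordinal $\delta$ guessing $E$, an ordinal $k<\kappa$, and a stationary set $T\subs\kappa$ with the following property.
\begin{itemize}
\item[$\circledast$] Whenever $\delta\in y(\beta,m)$, there is a club $D\subs\kappa$ such that for each $i\in T\cap D$ we have $G_{\beta,m,i,k}(\alpha)=\xi$ for all large enough $\alpha<\gamma^\delta_i$.
\end{itemize}
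\end{claim}

Here is the idea. From an ordinal $\alpha$ just below $\gamma^\delta_i$, any $\beta>\delta$ can compute a function of $k<i$ that approximates a certain exact upper bound. Rounding up to a small set recovers the exact upper bound, except on an initial segment of $i$ that depends on $\beta$. If $i$ is a limit ordinal, this error can be removed by passing to a fixed representative modulo bounded changes. So all these $\beta$ recover the very same function $h^\delta_i$. These functions are large near $i$, and a diagonal intersection shows that they must then also be large at certain fixed coordinates $k$. The colors come from those coordinates.

\begin{proof}[Proof of Claim \ref{library}]
We choose functions $g_\gamma\in\prod_{k<\kappa}\rho_k$ by recursion on $\gamma<\lambda$. Given $\langle g_\alpha:\alpha<\gamma\rangle$, define for \emph{every} $\beta<\lambda$ and $k<\kappa$
\begin{equation}\label{pi}
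\pi_\beta(\gamma,k)=\sup\{g_\alpha(k):\alpha\in y(\beta,k)\cap\gamma\}+\otp(y(\beta,k)),
\end{equation}
where $+$ is ordinal addition. As $|y(\beta,k)|<\rho_k$, we have $\pi_\beta(\gamma,k)<\rho_k$. By $(\ast)$ we may choose $g_\gamma$ so that
\begin{equation}\label{bound}
\pi_\beta(\gamma,\cdot)<^*g_\gamma\quad\text{for all }\beta<\lambda.
\end{equation}
This completes the recursion.

The ordinal $\pi_\beta(\gamma,k)$ is non-decreasing in $\gamma$, and it depends on $\gamma$ only through the set $y(\beta,k)\cap\gamma$. Moreover,
\begin{align}
\alpha\in y(\beta,k)\cap\gamma&\ \Longrightarrow\ g_\alpha(k)\leq\pi_\beta(\gamma,k),\label{lower}\\
\alpha\in y(\beta,k)&\ \Longrightarrow\ \pi_\alpha(\gamma,k)<\pi_\beta(\gamma,k).\label{mono}
\end{align}
For (\ref{mono}), note that by (Y2) the passage from $\alpha$ to $\beta$ does not decrease the first summand in (\ref{pi}) and strictly increases the second.

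If $\alpha<\beta$, then $g_\alpha\leq^*\pi_\beta(\beta,\cdot)<^*g_\beta$. If $\beta$ is a limit, then (Y3) gives in the same way
\[
\sup\{g_\alpha:\alpha\in e_\beta\}\leq^*\pi_\beta(\beta,\cdot)<^*g_\beta.
\]
So by Fact~\ref{eub} the sequence $\langle g_\alpha:\alpha<\lambda\rangle$ has an exact upper bound $g$ with respect to $<^*$, and $\cf(g(k))$ tends to $\mu$. After changing $g$ on a bounded set, we may assume that
\begin{equation}\label{gsize}
\kappa<\cf(g(k))\leq g(k)\leq\rho_k\quad\text{for all }k<\kappa.
\end{equation}

Let $L$ be the set of nonzero limit ordinals below $\kappa$. For $i\in L$, fix a set
\[
R_i\subs\prod_{k<i}g(k)
\]
such that each member of this product agrees on a final segment of $i$ with exactly one member of $R_i$. We call that member its \emph{representative}.

\begin{subclaim}\label{recover}
There are $h^\delta_i\in R_i$, for $\delta\in S$ and $i\in L$, and functions $U_{\beta,m,i}:\lambda\to R_i$, for $\beta<\lambda$, $m<\kappa$ and $i\in L$, with the following properties.
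\begin{enumerate}
\item[(a)] If $\alpha<\delta\in S$, then for club many $i\in L$ we have $g_\alpha(k)<h^\delta_i(k)$ for all large enough $k<i$.
\item[(b)] If $\delta\in S\cap y(\beta,m)$, then for club many $i\in L$ we have $U_{\beta,m,i}(\alpha)=h^\delta_i$ for all large enough $\alpha<\gamma^\delta_i$.
\end{enumerate}
\end{subclaim}

\begin{proof}
Let $\Omega=\{(i,k):i\in L,\ k<i\}$. Let $J$ consist of those $X\subs\Omega$ such that $\{k<i:(i,k)\in X\}$ is bounded in $i$ for club many $i\in L$. Since $\kappa$ is regular and uncountable, $J$ is a proper ideal. It contains $\{(i,k)\in\Omega:k<k_0\}$ for each $k_0<\kappa$. We regard a function $u$ on $\kappa$ as the function $(i,k)\mapsto u(k)$ on $\Omega$. With this convention, $u<^*v$ implies $u<_Jv$.

Fix $\delta\in S$. For $\beta<\lambda$ define a function on $\Omega$ by
\[
p^\delta_\beta(i,k)=\pi_\beta(\gamma^\delta_i,k).
\]
By (\ref{mono}) and (Y1), the sequence $\langle p^\delta_\beta:\beta<\lambda\rangle$ is $<_J$-increasing. By (\ref{mono}) and (Y3), for limit $\beta$ we have
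\[
\sup\{p^\delta_\alpha:\alpha\in e_\beta\}\leq_Jp^\delta_\beta<_Jp^\delta_{\beta+1}.
\]
Fact~\ref{eub} now provides an exact upper bound $h^\delta$ modulo $J$ such that
\begin{equation}\label{hcof}
\{(i,k)\in\Omega:\cf(h^\delta(i,k))\leq\mu_m\}\in J\quad\text{for each }m<\kappa.
\end{equation}

We have $p^\delta_\beta(i,k)\leq\pi_\beta(\delta,k)$, so (\ref{bound}) shows that $g_\delta$ is an upper bound of the sequence. Hence $h^\delta\leq_Jg_\delta<_Jg$. Changing $h^\delta$ on a set in $J$, we may assume that $h^\delta(i,k)<g(k)$ everywhere. Now replace each of the functions $h^\delta(i,\cdot)$ by its representative, and call the result $h^\delta_i$. This is again a change on a set in $J$, so $h^\delta$ remains an exact upper bound satisfying (\ref{hcof}).

If $\alpha<\delta$, then $\alpha\in y(\delta,k)\cap\gamma^\delta_i$ for all large enough $i$ and $k$. By (\ref{lower}), $g_\alpha\leq_Jp^\delta_\delta<_Jh^\delta$. This is (a).

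For (b), fix $\beta<\lambda$ and $m<\kappa$, and let
\[
Z=\{h^\delta(i,k):\delta\in S\cap y(\beta,m),\ (i,k)\in\Omega\}.
\]
Then $|Z|\leq\mu_m$. For $\delta\in S\cap y(\beta,m)$ put
\[
u^\delta(i,k)=\sup(Z\cap h^\delta(i,k)).
\]
By (\ref{hcof}), $u^\delta<_Jh^\delta$. By exactness, $u^\delta<_Jp^\delta_{\beta'}$ for all large enough $\beta'<\lambda$. There are fewer than $\lambda$ ordinals $\delta$ to consider, so we can fix one $\beta^*=\beta^*(\beta,m)<\lambda$ such that
\begin{equation}\label{sandwich}
u^\delta<_Jp^\delta_{\beta^*}<_Jh^\delta\quad\text{for all }\delta\in S\cap y(\beta,m).
\end{equation}

For $i\in L$ and $\alpha<\lambda$, define $v_{i,\alpha}\in\prod_{k<i}g(k)$ as follows. The value $v_{i,\alpha}(k)$ is the least $\zeta\in Z$ with $\pi_{\beta^*}(\alpha,k)\leq\zeta<g(k)$, or $0$ if there is no such $\zeta$. Let $U_{\beta,m,i}(\alpha)$ be the representative of $v_{i,\alpha}$. This definition does not refer to any particular $\delta$.

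Suppose that $\delta\in S\cap y(\beta,m)$. By (\ref{sandwich}) there is a club of $i\in L$ such that
\[
\sup(Z\cap h^\delta_i(k))<\pi_{\beta^*}(\gamma^\delta_i,k)<h^\delta_i(k)\quad\text{for all large enough }k<i.
\]
Fix such an $i$. By (\ref{cof}) and (Y1), the set $y(\beta^*,i)\cap\gamma^\delta_i$ is bounded in $\gamma^\delta_i$. Let $\alpha<\gamma^\delta_i$ lie above its supremum. For every $k<i$ we then have $y(\beta^*,k)\cap\alpha=y(\beta^*,k)\cap\gamma^\delta_i$, and therefore
\[
\pi_{\beta^*}(\alpha,k)=\pi_{\beta^*}(\gamma^\delta_i,k).
\]
Since $h^\delta_i(k)\in Z\cap g(k)$, it follows that $v_{i,\alpha}(k)=h^\delta_i(k)$ for all large enough $k<i$. As $h^\delta_i\in R_i$, we conclude that $U_{\beta,m,i}(\alpha)=h^\delta_i$.
\end{proof}

For $k<\kappa$, call a set $I\subs g(k)$ \emph{$k$-large} if every club $E\subs\lambda$ is guessed by some $\delta$ for which
\[
\{i\in L:i>k\text{ and }h^\delta_i(k)\in I\}
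\]
is stationary in $\kappa$. Let $K$ be the set of $k<\kappa$ such that the interval $[\zeta,g(k))$ is $k$-large for every $\zeta<g(k)$.

\begin{subclaim}\label{unbounded}
$K$ is unbounded in $\kappa$.
\end{subclaim}

\begin{proof}
Suppose that $K\subs k_0<\kappa$. For $k\geq k_0$ choose $z(k)<g(k)$ and a club $E_k\subs\lambda$ witnessing that $[z(k),g(k))$ is not $k$-large. Put $z(k)=0$ for $k<k_0$. Since $g$ is exact, there are $\alpha<\lambda$ and $k_1\in[k_0,\kappa)$ such that $z(k)<g_\alpha(k)$ for all $k\geq k_1$.

Choose $\delta>\alpha$ guessing $\bigcap_{k_0\leq k<\kappa}E_k$. For each $k\geq k_0$ there is a club $D_k\subs L\setminus(k+1)$ such that $h^\delta_i(k)<z(k)$ for all $i\in D_k$. By the normality of the club filter on $\kappa$, club many $i>k_1$ belong to $D_k$ for every $k\in[k_0,i)$. For any such $i$,
\[
h^\delta_i(k)<z(k)<g_\alpha(k)\quad\text{whenever }k_1\leq k<i.
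\]
This contradicts part (a) of Subclaim~\ref{recover}.
\end{proof}

The last step is a familiar splitting argument for club-guessing ideals; compare \cite[Chapter III]{Shg} and \cite{E1}.

\begin{subclaim}\label{split}
For $k\in K$ there are pairwise disjoint $k$-large sets $I_{k,\xi}$, for $\xi<\cf(g(k))$.
\end{subclaim}

\begin{proof}
We show that for each $\zeta<g(k)$ there is $\zeta'\in(\zeta,g(k))$ such that $[\zeta,\zeta')$ is $k$-large. A recursion of length $\cf(g(k))$ then produces the required sets as consecutive intervals.

Suppose that this fails for $\zeta$. For each $\zeta'\in(\zeta,g(k))$, let the club $E_{\zeta'}$ witness that $[\zeta,\zeta')$ is not $k$-large. Since $g(k)<\lambda$, the intersection $E$ of these clubs is a club. As $k\in K$, some $\delta$ guessing $E$ satisfies $h^\delta_i(k)\geq\zeta$ for stationarily many $i$. By (\ref{gsize}), a single $\zeta'\in(\zeta,g(k))$ lies above $h^\delta_i(k)$ for all $i\in L\setminus(k+1)$. Thus $h^\delta_i(k)\in[\zeta,\zeta')$ for stationarily many $i$, although $\delta$ guesses $E_{\zeta'}$. This is a contradiction.
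\end{proof}

We can now define the functions promised in the claim. Suppose that $i\in L$, $k\in K\cap i$, and the value at $k$ of the function $U_{\beta,m,i}(\alpha)$ belongs to $I_{k,\xi}$. Then we put $G_{\beta,m,i,k}(\alpha)=\xi$. In all other cases we put $G_{\beta,m,i,k}(\alpha)=0$.

Let a club $E$ and an ordinal $\xi<\mu$ be given. Since $\cf(g(k))$ tends to $\mu$, Subclaim~\ref{unbounded} provides $k\in K$ with $\xi<\cf(g(k))$. The set $I_{k,\xi}$ is $k$-large, so there is $\delta$ guessing $E$ for which
\[
T=\{i\in L:i>k\text{ and }h^\delta_i(k)\in I_{k,\xi}\}
\]
is stationary. Now $\circledast$ follows from part (b) of Subclaim~\ref{recover}.
\end{proof}

\section{Defining the coloring}

This section and the next are devoted to the following theorem. Its conclusion is stronger than we need, since the upper block $b$ does not have to belong to $\mathcal A$.

\begin{thm}\label{directed}
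Let $\mu$ be singular of uncountable cofinality $\kappa$, let $\lambda=\mu^+$, and assume $(\ast)$. Then there is $c:[\lambda]^2\to\lambda$ with the following property. For every family $\mathcal A$ of $\lambda$ pairwise disjoint blocks and every $\tau<\lambda$, there is $\delta_0<\lambda$ such that for every block $b$ with $\min(b)>\delta_0$, some $a\in\mathcal A$ satisfies
\[
a\subs\delta_0\quad\text{and}\quad c[a\times b]=\{\tau\}.
\]
In particular, $\pr_1(\lambda,\lambda,\lambda,\kappa)$ holds.
\end{thm}

The last sentence follows from the rest because at most $\mu$ members of $\mathcal A$ meet $\delta_0+1$.

We keep the notation of the previous section, and fix $d$ as in Claim~\ref{code} and the functions $G_{\beta,m,i,k}$ as in Claim~\ref{library}. These functions provide $\mu$ colors. To get $\lambda$ colors we follow the idea of \cite[Section 5]{ES1}: we recover from the pair an ordinal $\gamma$ that is the same for all members of the upper block, and then apply the surjection $s_\gamma:\mu\to\gamma$.

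For $\beta<\lambda$ and $m<\kappa$ let
\[
Y(\beta,m)=\{\gamma^\delta_i:\delta\in S\cap y(\beta,m),\ i<\kappa\}.
\]
This set has cardinality at most $\mu_m$. Given $\alpha<\beta<\lambda$, write $d(\alpha,\beta)=(m_0,m_1,i,k)$ and define
\begin{align}
\gamma(\alpha,\beta)&=\min(Y(\beta,m_0)\setminus\alpha),\notag\\
\xi(\alpha,\beta)&=G_{\beta,m_1,i,k}(\alpha),\notag\\
c(\alpha,\beta)&=s_{\gamma(\alpha,\beta)}(\xi(\alpha,\beta)).\label{color}
\end{align}
When $Y(\beta,m_0)\setminus\alpha$ is empty, we let $c(\alpha,\beta)=0$.

The next claim reduces Theorem~\ref{directed} to the choice of a few ordinals.

\begin{claim}\label{suffices}
Let $a$ and $b$ be blocks and let $\tau<\lambda$. Suppose that there are $\gamma^*<\lambda$, $\xi<\mu$ and $m_0,m_1,i,k<\kappa$ such that the following hold for all $\alpha\in a$ and $\beta\in b$.
\begin{enumerate}
\item[(R1)] $\alpha<\gamma^*<\beta$ and $s_{\gamma^*}(\xi)=\tau$.
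\item[(R2)] $d(\alpha,\beta)=(m_0,m_1,i,k)$.
\item[(R3)] $\gamma^*\in Y(\beta,m_0)$, and $Y(\beta,m_0)$ is disjoint from $[\alpha,\gamma^*)$.
\item[(R4)] $G_{\beta,m_1,i,k}(\alpha)=\xi$.
\end{enumerate}
Then $c[a\times b]=\{\tau\}$.
\end{claim}

\begin{proof}
Let $\alpha\in a$ and $\beta\in b$. By (R2) and (R3), $\gamma(\alpha,\beta)=\gamma^*$. By (R2) and (R4), $\xi(\alpha,\beta)=\xi$. So $c(\alpha,\beta)=\tau$ by (\ref{color}) and (R1).
\end{proof}

\section{Meeting the requirements}

Fix a family $\mathcal A$ of $\lambda$ pairwise disjoint blocks and a color $\tau<\lambda$. We first choose $\delta_0$, and then show that (R1)--(R4) can be met for every block above it.

Let $E$ be the club that Claim~\ref{code} provides for $\mathcal A$. For each $\epsilon<\lambda$ and $\xi<\mu$, apply Claim~\ref{library} to the club $E\setminus(\epsilon+1)$ and the ordinal $\xi$. This gives an ordinal $\delta(\epsilon,\xi)$ guessing $E\setminus(\epsilon+1)$, an ordinal $k(\epsilon,\xi)<\kappa$, and a stationary set $T(\epsilon,\xi)\subs\kappa$ that together satisfy $\circledast$ for $\xi$. The set
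\[
E'=\{\gamma<\lambda:\tau<\gamma,\text{ and }\delta(\epsilon,\xi)<\gamma\text{ for all }\epsilon<\gamma\text{ and }\xi<\mu\}
\]
is a club in $\lambda$. Let $\delta_0$ guess $E'$.

\begin{claim}\label{find}
For every block $b$ with $\min(b)>\delta_0$ there is $a\in\mathcal A$ such that $a\subs\delta_0$ and the hypotheses of Claim~\ref{suffices} hold.
\end{claim}

\begin{proof}
\emph{Choosing $m_0$, $\gamma^*$ and $\xi$.} Since $|b|<\kappa$, by (Y1) there is $m_0<\kappa$ such that $\delta_0\in y(\beta,m_0)$ for all $\beta\in b$. Let
\[
\gamma^*=\gamma^{\delta_0}_{m_0}.
\]
Then $\gamma^*\in E'$, and $\gamma^*\in Y(\beta,m_0)$ for all $\beta\in b$. The set $\bigcup_{\beta\in b}Y(\beta,m_0)$ has cardinality at most $\mu_{m_0}$, so by (\ref{cof})
\begin{equation}\label{eps}
\epsilon=\sup\bigcup_{\beta\in b}\bigl(Y(\beta,m_0)\cap\gamma^*\bigr)<\gamma^*.
\end{equation}
Since $\tau<\gamma^*$, we can choose $\xi<\mu$ with $s_{\gamma^*}(\xi)=\tau$.

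\smallskip
\emph{Choosing $k$, $m_1$ and $i$.} Let $\delta_1=\delta(\epsilon,\xi)$, $k=k(\epsilon,\xi)$ and $T=T(\epsilon,\xi)$. As $\gamma^*\in E'$, we have $\delta_1<\gamma^*$. Choose $m_1<\kappa$ such that $\delta_1\in y(\beta,m_1)$ for all $\beta\in b$. For each $\beta\in b$, let $D_\beta\subs\kappa$ be the club given by $\circledast$ for $\beta$ and $m_1$. There are fewer than $\kappa$ of these clubs, so we can choose
\[
i\in T\cap\bigcap_{\beta\in b}D_\beta.
\]
Put $\gamma=\gamma^{\delta_1}_i$. Since $\delta_1$ guesses $E\setminus(\epsilon+1)$, we have $\gamma\in E$ and
\[
\epsilon<\gamma<\delta_1<\gamma^*<\delta_0<\min(b).
\]
For each $\beta\in b$, the function $G_{\beta,m_1,i,k}$ has the constant value $\xi$ on a final segment of $\gamma$. As $\cf(\gamma)>\kappa$, there is $\epsilon'\in[\epsilon,\gamma)$ such that
\begin{equation}\label{tail}
G_{\beta,m_1,i,k}(\alpha)=\xi\quad\text{for all }\beta\in b\text{ and }\alpha\in(\epsilon',\gamma).
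\end{equation}

\smallskip
\emph{Choosing $a$.} Apply Claim~\ref{code} to $\epsilon'$, $\gamma$, $b$ and $t=(m_0,m_1,i,k)$. We obtain $a\in\mathcal A$ such that $a\subs(\epsilon',\gamma)$ and $d$ is constantly $t$ on $a\times b$. In particular $a\subs\delta_0$, and (R1) and (R2) hold. Every member of $a$ lies above $\epsilon$, so (R3) follows from (\ref{eps}). Finally, (R4) follows from (\ref{tail}).
\end{proof}

Claims~\ref{suffices} and~\ref{find} complete the proof of Theorem~\ref{directed}.

\section{Conclusions}

It remains to dispose of the assumption $(\ast)$. Recall that $\pp(\mu)$ is the supremum of the cardinals $\cf(\prod\mathfrak a/D)$, where $\mathfrak a\subs\mu$ is a set of $\cf(\mu)$ regular cardinals and $D$ is an ultrafilter on $\mathfrak a$ containing no set bounded in $\mu$. Each of these cofinalities is at least $\mu^+$.

\begin{thm}\label{main}
For every singular cardinal $\mu$ of uncountable cofinality,
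\[
\pr_1(\mu^+,\mu^+,\mu^+,\cf(\mu))
\]
holds.
\end{thm}

\begin{proof}
Eisworth \cite{E2} proved that this principle holds for every singular $\mu$ with $\pp(\mu)=\mu^+$. So assume that $\pp(\mu)>\lambda=\mu^+$. By Theorem~\ref{directed}, it suffices to find a sequence as in $(\ast)$. The argument for this is standard.

Fix $\mathfrak a$ and $D$ as above with $\cf(\prod\mathfrak a/D)>\lambda$. We may assume that $\min(\mathfrak a)>\kappa$. Let $J_{<\chi}$ be the ideal of those subsets of $\mathfrak a$ that belong to no ultrafilter $D'$ with $\cf(\prod\mathfrak a/D')\geq\chi$. We use two basic theorems of pcf theory \cite[Sections 3 and 4]{AM}:
\begin{itemize}
\item any $\lambda$ members of $\prod\mathfrak a$ have an upper bound in $\prod\mathfrak a$ modulo $J_{<\lambda^+}$, and
\item $J_{<\lambda^+}$ is generated by $J_{<\lambda}$ together with one set $\mathfrak b$, possibly empty.
\end{itemize}
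Since $\mathfrak b\notin D$, the set $\mathfrak a\setminus\mathfrak b$ is unbounded in $\mu$. Choose an increasing sequence $\langle\rho_k:k<\kappa\rangle$ from this set that is cofinal in $\mu$.

Every member of $J_{<\lambda}$ is bounded in $\mu$. Indeed, an unbounded set belongs to an ultrafilter containing no bounded set, and the corresponding ultraproduct has cofinality at least $\lambda$. Hence every member of $J_{<\lambda^+}$ contains $\rho_k$ for only boundedly many $k$. The first of the two theorems now gives $(\ast)$.
\end{proof}

\begin{cor}
If $\mu$ is any cardinal of uncountable cofinality, then $\mu^+\nrightarrow[\mu^+]^2_{\mu^+}$. Consequently, a successor cardinal can be J\'onsson only if its predecessor is singular of countable cofinality.
\end{cor}

\begin{proof}
For singular $\mu$ of uncountable cofinality, the partition relation follows from Theorem~\ref{main}. For regular $\mu$, including $\mu=\aleph_0$, it is a theorem of Todor\v{c}evi\'c \cite{T}. A witnessing coloring makes $\mu^+$ into a J\'onsson algebra.
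\end{proof}

Thus both parts of \cite[Question 8.4]{Sh666} have a positive answer in uncountable cofinality. For these cardinals, the conclusion of \cite[Theorem 1]{ES1} needs no assumption about winning strategies. The number of colors in Theorem~\ref{main} is as large as it can be. Granting large cardinals, so is the size of the blocks: if $\mu$ is a singular limit of strongly compact cardinals, then $\pr_1(\mu^+,\mu^+,2,\cf(\mu)^+)$ fails \cite[Proposition 2.9]{RZ}.

We make no claim about singular cardinals of countable cofinality. The club guessing of Fact~\ref{guess} is not the only obstacle there. The representatives $h^\delta_i$ are taken at limit ordinals below $\cf(\mu)$, and Subclaim~\ref{unbounded} rests on the normality of the club filter on $\cf(\mu)$. Neither is available when $\cf(\mu)=\aleph_0$.

\end{document}
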